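\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\keyword}[1]{\textbf{\emph{#1}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SP}{\mathrm{Sp}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\sgn}{sgn}

\title[Noncommutative Polygons and Maximal Borel Anosov Representations]
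{Noncommutative Polygons and Maximal Borel Anosov Representations Which Are Not Hitchin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We view $\SP(2n,\R)$ as a group of $2\times2$ matrices over the involutive ring
$\Mat_n(\R)$ and consider polygons whose noncommutative cluster variables have
leading minors of prescribed signs. Chebyshev polynomials provide such polygons,
amalgamation preserves them, and the signs force a definite noncommutative angle.
We glue one of them into a punctured torus and close up the surface. For every
$n\geq3$ and every genus at least two this gives Zariski dense representations into
$\SP(2n,\R)$ which are maximal and Borel Anosov but not Hitchin. Together with a
theorem of Davalo, this shows that the two properties characterize Hitchin
representations exactly when $n\leq2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
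\tableofcontents

\section{Introduction}

A closed hyperbolic surface can be built from four points on a circle. Let
$M,N\in\SL_2(\R)$ translate far along the two diagonals of the ideal square they
span. These matrices generate the holonomy of a torus with one hole. A half rotation
$J$ about a point on the axis of their commutator inverts the commutator, so
\begin{equation}\label{eqn:GenusTwo}
  [M,N]\,[JMJ^{-1},JNJ^{-1}]=\id ,
\end{equation}
and we obtain the holonomy of a surface of genus two. Among all representations of a
closed surface group into $\SL_2(\R)$, such holonomies can be recognized in two ways.
Their Euler number is extremal \cite{Gol}, and their eigenvalues grow exponentially
with the length of a curve.

In $\SP(2n,\R)$ these two conditions define different classes. A representation is
\emph{maximal} if its Toledo number is as large as possible \cite{BIW}. It is
\emph{Borel Anosov} if the ratio of any two consecutive eigenvalues grows
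exponentially \cite{Lab,GW,KP}. The \emph{Hitchin} representations \cite{Hit} are the
deformations of a hyperbolic holonomy followed by the irreducible representation of
$\SL_2(\R)$. They belong to both classes \cite{Lab,BILW}. This raises the converse
question:
\begin{center}
\emph{Is every maximal Borel Anosov representation into $\SP(2n,\R)$ Hitchin?}
\end{center}

Davalo \cite{Dav}, taking up a question from Canary's lecture notes \cite{Can}, proved
that the answer is yes for $n=2$. For every $n$ he showed that such representations
satisfy one of the hyperconvexity properties of Hitchin representations, called $H_n$.
In special linear groups there are Borel Anosov representations which are not Hitchin.
Barbot found them in $\SL_3(\R)$ \cite{Bar}, Bronstein and Davalo constructed large
deformations of his examples \cite{BD}, and Yao and Zhang recently gave examples in
$\SL_{6k}(\R)$ \cite{YZ}. To our knowledge no maximal example was known, and the
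question above was open for every $n\geq3$.

In this paper we settle all of these cases. The answer is no, for every $n\geq3$ and
every closed oriented surface of genus at least two (Theorem~\ref{thm:Main}). For odd
$n$ we also show that the maximal Borel Anosov representations fall into at least
$\varphi(2n+2)/2$ deformation classes, where $\varphi$ is Euler's function.

We use the language of the paper \cite{GKW} of Greenberg, Kaufman and Wienhard.
Building on \cite{ABRRW,AGRW}, they treat $\SP(2n,\R)$ as a version
$\SP_2(\A,\sigma)$ of $\SL_2$ over the ring $\A=\Mat_n(\R)$. They transfer
constructions with ideal polygons to this group using the cluster variables and the
additive angles of Berenstein and Retakh \cite{BR}. In particular they amalgamate
polygons along an edge with variable $1$, and they glue a square into a punctured
torus to generalize the Markov numbers. We apply two similar operations to carry out
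the construction \eqref{eqn:GenusTwo} over $\A$, and use the additive angles to prove
maximality.

The new ingredient is a condition on signs. A cluster variable $X_{ij}$ is an
$n\times n$ matrix, so its leading principal minors have a vector of signs
$\sgn X_{ij}$. We fix $\eps\in\{\pm1\}^n$ and ask that
\[ \sgn X_{ij}=\eps^{\,j-i-n} \]
for all sufficiently long diagonals of a polygon. There is such a polygon with $2n+2$
sides for
\[ \eps_k=\sgn\sin\frac{(k+1)q\pi}{2n+2}, \]
whenever $q\leq n$ is a positive integer prime to $2n+2$. Every such choice leads to
a maximal Borel Anosov representation. A choice other than $q=1$ exists precisely when
$n\geq3$.

The polygons with $2n+2$ sides are symmetric examples of the Lagrangian
configurations of Conley and Ovsienko \cite{CO}. The way we assemble them was
suggested by the flat surfaces which describe large holomorphic differentials, where
each zero contributes a regular polygon \cite{DW,LTW,BD}. Our proofs use no analysis
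of differentials. The last step is a ping-pong argument in an amalgam, in the spirit
of \cite{DK}, which we carry out with Birkhoff's contraction theorem.

\subsection{Outline of the Paper}
Section~\ref{sec:Flags} sets up flags and angles over $\A$ and lists the results we
quote. In Section~\ref{sec:Polygons} we construct signed polygons, amalgamate them,
and compute their angles. Section~\ref{sec:Torus} turns a signed polygon with $4n$
sides into a representation of the punctured torus group. In
Section~\ref{sec:Closed} we close up the surface and prove the main theorem.

\section{Flags over an Involutive Ring}\label{sec:Flags}

Throughout, $\A=\Mat_n(\R)$, the anti-involution $\sigma$ is the transpose, and
$G=\SP_2(\A,\sigma)=\SP(2n,\R)$. In this section we recall the noncommutative angles
and explain how the same variables record the position of full flags.

\subsection{Noncommutative Angles}
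We read a vector $\bF=(F_1,F_2)\in\A^2$ as a list of $n$ columns in $\R^{2n}$. Then
\[ \omega(\bF,\bG)=\sigma(F_1)G_2-\sigma(F_2)G_1\in\A \]
is the matrix of symplectic products of the columns of $\bF$ with those of $\bG$. We
also write $\omega$ for the symplectic form on $\R^{2n}$. The $\sigma$-affine plane
$\A^2_\omega$ of \cite{ABRRW,GKW} is the set of ordered bases of Lagrangians.

\begin{definition}
The \keyword{variables} of a family $(\bF_i)$ in $\A^2_\omega$ are
$X_{ij}=\omega(\bF_i,\bF_j)$. When $X_{il}$ and $X_{jl}$ are invertible, the
\keyword{angle} at $l$ between $i$ and $j$ is
$T_l^{ij}=X_{il}^{-1}X_{ij}\,\sigma(X_{jl})^{-1}$.
\end{definition}

These are the variables and angles of \cite{BR,GKW} up to sign, since here
$X_{ji}=-\sigma(X_{ij})$. We include the short proof of their basic property because
we will use its coordinates.

\begin{lemma}\label{lem:Additive}
Angles are symmetric matrices, and $T_l^{hj}=T_l^{hi}+T_l^{ij}$.
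\end{lemma}
\begin{proof}
Apply an element of $G$ so that $\bF_l=(0,1)$. Then $\bF_i=(A_i,Z_iA_i)$ with
$A_i=\sigma(X_{il})$ invertible and $Z_i$ symmetric. We find
$X_{ij}=\sigma(A_i)(Z_j-Z_i)A_j$, so $T_l^{ij}=Z_j-Z_i$.
\end{proof}

\subsection{Oriented Flags}
For $1\leq k\leq n$ let $\bF^{(k)}\in\Lambda^k\R^{2n}$ be the wedge of the first $k$
columns of $\bF$. The form $\omega$ induces a form $\omega_k$ on $\Lambda^k\R^{2n}$
with $\omega_k(y,x)=(-1)^k\omega_k(x,y)$. The number $\omega_k(\bF^{(k)},\bG^{(k)})$
is the $k$-th leading principal minor of $\omega(\bF,\bG)$. For $X\in\A$ we write
$\sgn X\in\{-1,0,1\}^n$ for the signs of these minors. Sign vectors are multiplied
entry by entry.

\begin{definition}
An \keyword{oriented flag} is an element of $\A^2_\omega$ up to right multiplication
by upper triangular matrices with positive diagonal. Two oriented flags are
\keyword{transverse} if $\sgn\omega(\bF,\bG)$ has no zero entry.
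\end{definition}

An oriented flag is thus a full isotropic flag together with the rays of the vectors
$\bF^{(k)}$, and transversality has its usual meaning. From now on bold letters denote
oriented flags. In formulas we use arbitrary representatives, which changes neither
$\sgn X_{ij}$ nor the signature of an angle. For $\eta\in\{\pm1\}^n$ we define
$\eta\cdot\bF$ by $(\eta\cdot\bF)^{(k)}=\eta_k\bF^{(k)}$. We write $-\bF$ for the image
of $\bF$ under $-\id\in G$.

It is convenient to index a symplectic basis of $\R^{2n}$ by $\Z$. We require
$e_{i+2n}=-e_i$, $\omega(e_i,e_{i+n})=1$, and $\omega(e_i,e_j)=0$ for $|i-j|<n$. Let
\[ (\kappa_1,\dots,\kappa_{2n})=(0,1,-1,2,-2,\dots,n), \]
which lists the residues modulo $2n$ by increasing distance from $\frac14$. The
\keyword{standard flags} are
\[ \bE_i=(e_{i+\kappa_1}\,|\,\cdots\,|\,e_{i+\kappa_n}). \]
Each $\bE_i^{(k)}$ is a wedge of $k$ consecutive basis vectors. We have
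$\bE_{i+2n}=-\bE_i$ and $\omega(\bE_i,\bE_{i+n})=1$. The shift $e_i\mapsto e_{i+1}$
lies in $G$, and we call its $n$-th power $\Omega$. Note that $\Omega^2=-\id$.

A function $\mu\colon\Z\to\R$ with $\mu(i+n)=-\mu(i)$ defines an element $d(\mu)\in G$
by $d(\mu)e_i=\exp(\mu(i))e_i$. These elements form a group $D$ which fixes every
$\bE_i$, and $\Omega\, d(\mu)\,\Omega^{-1}=d(-\mu)$. The stabilizer of $\bE_i$ is
$U_iD$, where $U_i$ is a maximal unipotent subgroup. We call $\mu$
\keyword{dominant} if $\mu(\kappa_1)>\dots>\mu(\kappa_{2n})$.

Fix a dominant $\mu_0$ and put $d_r=d(r\mu_0)$. As $r\to+\infty$ we have
$d_r^{-1}ud_r\to\id$ for $u\in U_0$. After division by a positive scalar we also have
\begin{equation}\label{eqn:RankOne}
 \Lambda^kd_r\to\omega_k(\,\cdot\,,\bE_n^{(k)})\,\bE_0^{(k)},\hspace{3pc}
 \Lambda^kd_r^{-1}\to\omega_k(\bE_0^{(k)},\,\cdot\,)\,\bE_n^{(k)}.
\end{equation}

\subsection{Steps and Half-Turns}

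\begin{definition}
A \keyword{step} is a pair of oriented flags $(g\bE_0,g\bE_1)$ with $g\in G$. A
\keyword{half-turn} is a sequence $(g\bE_0,\dots,g\bE_n)$ with $g\in G$.
\end{definition}

\begin{lemma}\label{lem:HalfTurn}
\leavevmode
\begin{enumerate}
\item A sequence $(\bF_0,\dots,\bF_n)$ whose consecutive pairs are steps is a
half-turn.
\item Given an oriented flag and a transverse unoriented flag, there is a unique
half-turn from the first to some orientation of the second. It depends continuously
on the two flags.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $\bF_i=\bE_i$ for $0\leq i\leq j$, where $j<n$. Then
$\bF_{j+1}=u\bE_{j+1}$ with $u\in U_j$. We may take $u$ to be a product of elements of
those root groups which lie in $U_j$ but not in $U_{j+1}$. The root group which adds a
multiple of $e_a$ to $e_b$ lies in $U_i$ if and only if $a$ is closer than $b$ to
$i+\frac14$ in $\R/2n\Z$. This holds for exactly $n$ consecutive residues $i$. For the
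factors of $u$ these residues must be $j-n+1,\dots,j$. Hence $u$ fixes
$\bE_0,\dots,\bE_j$, and applying $u^{-1}$ completes the induction.

(2) The group $G$ acts transitively on such pairs of flags. The stabilizer of the
standard pair is $D$, which fixes the standard half-turn.
\end{proof}

\subsection{Three Classes of Representations}
Let $\Gamma$ be the fundamental group of a closed oriented surface of genus at least
two, and let $|\gamma|_\infty=\lim|\gamma^l|/l$ be the stable word length. We write
$\lambda_1(g)\geq\dots\geq\lambda_{2n}(g)$ for the moduli of the eigenvalues of
$g\in G$. We will use the following known facts.

\begin{theorem}\label{thm:Known}
Let $\rho\colon\Gamma\to G$ be a representation.
\begin{enumerate}
\item \cite{KP} If there is $\delta>0$ such that
$\log(\lambda_k/\lambda_{k+1})(\rho(\gamma))\geq\delta|\gamma|_\infty$ for all
$\gamma\in\Gamma$ and $1\leq k\leq n$, then $\rho$ is Borel Anosov.
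\item \cite{Lab,GW} Being Borel Anosov is an open condition. A Borel Anosov
representation has a continuous equivariant limit map from $\partial\Gamma$ to full
isotropic flags. It sends distinct points to transverse flags, and the attracting point
of $\gamma\neq1$ to the attracting flag of $\rho(\gamma)$.
\item \cite{BIW} If there is a continuous equivariant map from $\partial\Gamma$ to
Lagrangians which sends positively oriented triples to triples of Maslov index $n$,
then $\rho$ is maximal.
\item \cite{FG} If $\rho$ is Hitchin, then its limit map sends triples of distinct
points to positive triples of flags.
\end{enumerate}
\end{theorem}

Up to sign, the Maslov index of three transverse Lagrangians is the signature of any
of their angles. From positivity we need only one consequence. Extend isotropic flags
to complete flags by orthogonal complements. If $(E,E',E'')$ is positive, there is a
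basis $b_l\in E^l\cap E'^{\,2n+1-l}$ such that, for each $k$, all Pl\"ucker coordinates
of $E''^{\,k}$ in this ordered basis have the same sign.

\section{Signed Polygons}\label{sec:Polygons}

An ideal polygon in the hyperbolic plane lifts to an antiperiodic sequence of vectors
in $\R^2$ whose variables $X_{ij}$ are positive within a period. In this section we
generalize this notion to $\A$. Fix $\eps\in\{\pm1\}^n$.

\begin{definition}
Let $m\geq2n$ be even. An \keyword{$\eps$-polygon} with $m$ sides is a sequence of
oriented flags $(\bF_i)_{i\in\Z}$ such that consecutive pairs are steps,
$\bF_{i+m}=-\bF_i$, and
\begin{equation}\label{eqn:Signs}
 \sgn X_{ij}=\eps^{\,j-i-n}\hspace{2pc}\text{whenever } n\leq j-i\leq m-n.
\end{equation}
\end{definition}

\begin{remark}\label{rem:Range}
We have $\sgn X_{j,i+m}=\sgn\sigma(X_{ij})=\sgn X_{ij}$. Since $m$ is even, it is
therefore enough to check \eqref{eqn:Signs} for $0\leq i<j\leq m$.
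\end{remark}

\subsection{Chebyshev Polygons}

\begin{proposition}\label{prop:Chebyshev}
Let $1\leq q\leq n$ be prime to $2n+2$. Put $\theta=q\pi/(2n+2)$ and
\begin{equation}\label{eqn:Epsilon}
 \eps_k=\sgn\sin((k+1)\theta),\hspace{2pc}1\leq k\leq n.
\end{equation}
Then $\eps\in\{\pm1\}^n$, and there is an $\eps$-polygon with $2n+2$ sides.
\end{proposition}
\begin{proof}
Let $m=2n+2$. No $\eps_k$ vanishes because $m$ does not divide $(k+1)q$.

Put $s=2\cos\theta$. Define $f\colon\Z\to\R$ by $f(l+m)=-f(l)$ and, for $0\leq l<m$, by
\[ f(n)=f(n+2)=1,\hspace{2pc} f(n+1)=s,\hspace{2pc} f(l)=0\text{ otherwise.} \]
This function is odd. Take a basis $u_0,\dots,u_{m-1}$ of $\R^m$, extend it by
$u_{i+m}=-u_i$, and give $\R^m$ the skew form $(u_i,u_j)\mapsto f(j-i)$. The vectors
$\sum_{j=0}^{m-1}z^ju_j$ with $z^m=-1$ are a basis of the complexification. Pairing
$u_i$ with such a vector gives $z^{i+n}(1+sz+z^2)$, so they are eigenvectors of the
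Gram matrix. The roots of $1+sz+z^2$ are $-\exp(\pm\sqrt{-1}\,\theta)$. They are
distinct, and they satisfy $z^m=-1$ because $q$ is odd. The kernel of the form
therefore has dimension two.

Identify the quotient by the kernel with $(\R^{2n},\omega)$, and let $v_i$ be the image
of $u_i$. The Gram matrix of $2n$ consecutive $v_i$ has two zero diagonal blocks and
two invertible triangular blocks, so these vectors are independent. Set
\[ \bF_i=(v_{i+\kappa_1}\,|\,\cdots\,|\,v_{i+\kappa_n}). \]
The flags $\bF_i$ and $\bF_{i+1}$ involve $n+1$ consecutive vectors. These have the
same symplectic products as the corresponding $e_j$, so $(\bF_i,\bF_{i+1})$ is a step
by Witt's theorem.

The $k$-th leading minor of $X_{ij}$ is $\det\big(f(j-i+b-a)\big)_{1\leq a,b\leq k}$.
For $j-i=n$ and $j-i=n+2$ this matrix is unitriangular. For $j-i=n+1$ it is
tridiagonal, with $s$ on the diagonal and $1$ beside it. Its determinant is then the
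Chebyshev polynomial $\sin((k+1)\theta)/\sin\theta$, which has sign $\eps_k$.
\end{proof}

\begin{example}
Take $n=q=3$, so that $s=\sqrt{2-\sqrt2}$. We get an octagon whose longest diagonals
carry the variable
\[ X_{i,i+4}=\begin{bmatrix}s&1&1\\1&s&0\\1&0&s\end{bmatrix}. \]
The leading minors are $s$, $1-\sqrt2$ and $-\sqrt2\,s$. Thus $\eps=(1,-1,-1)$.
\end{example}

\subsection{Amalgamation}
The ends of a half-turn are joined by a diagonal with variable $1$. We amalgamate two
polygons along such a diagonal, after a large shear by $d_r$. The effect of the shear
is to straighten each polygon as seen from the other one.

\begin{lemma}\label{lem:Straighten}
Let $(\bF_i)$ be an $\eps$-polygon with $m$ sides. Let $0\leq i\leq m-n$ and
$i'=\min(i,n)$. As $r\to\infty$ we have
\[ d_r^{-1}\bF_i\to\eps^{\,i-i'}\cdot\bE_{i'}\ \text{ if }\bF_0=\bE_0,\hspace{3pc}
   d_r\bF_i\to\eps^{\,i-i'}\cdot\bE_{n+i'}\ \text{ if }\bF_0=\bE_n. \]
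\end{lemma}
\begin{proof}
Suppose $\bF_0=\bE_0$. By Lemma~\ref{lem:HalfTurn} there is $u\in U_0$ with
$\bF_i=u\bE_i$ for $0\leq i\leq n$. For these $i$ we get
$d_r^{-1}\bF_i=d_r^{-1}ud_r\bE_i\to\bE_i$. For $i\geq n$ we have
$\sgn\omega(\bE_0,\bF_i)=\eps^{i-n}$, and the claim follows from \eqref{eqn:RankOne}.
The second limit is obtained from the first by applying $\Omega$.
\end{proof}

\begin{proposition}\label{prop:Amalgam}
If there are $\eps$-polygons with $m$ and $m'$ sides, then there is one with
$m+m'-2n$ sides.
\end{proposition}
\begin{proof}
Call the polygons $(\bF_i)$ and $(\bF'_j)$. Put $p=m-n$ and $p'=m'-n$, and note that
$p\equiv n$ modulo $2$. By Lemma~\ref{lem:HalfTurn} we can move the polygons
separately by $G$ so that
\[ \bF_{p+l}=\bE_{n+l}\hspace{1pc}\text{and}\hspace{1pc}\bF'_{l-n}=\bE_l
   \hspace{2pc}\text{for }0\leq l\leq n. \]
Then $\bF_0=\bE_0$, $\bF_p=\bF'_0=\bE_n$ and $\bF'_{p'}=-\bE_0$. These three flags are
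fixed by $d_r$, so we can define
\[ \bG_i=\bF_i\quad(0\leq i\leq p),\hspace{2pc}
   \bG_{p+j}=d_r\bF'_j\quad(0\leq j\leq p'),\hspace{2pc}
   \bG_{i+p+p'}=-\bG_i. \]
Consecutive pairs of this sequence are steps. Condition \eqref{eqn:Signs} holds when
both indices lie in $[0,p]$ and when both lie in $[p,p+p']$. By
Remark~\ref{rem:Range} it remains to show that, for large $r$,
\[ \sgn\omega(\bF_i,d_r\bF'_j)=\eps^{\,j-i} \]
whenever $0\leq i\leq p$, $0\leq j\leq p'$ and $n-p\leq j-i\leq p'-n$.

First suppose $j\geq i$, and let $i'=\min(i,n)$. We have
$\omega(\bF_i,d_r\bF'_j)=\omega(d_r^{-1}\bF_i,\bF'_j)$, and
$d_r^{-1}\bF_i\to\eps^{i-i'}\cdot\bF'_{i'-n}$ by Lemma~\ref{lem:Straighten}. The
difference $j-(i'-n)$ lies in $[n,p']$. Condition \eqref{eqn:Signs} for the second
polygon shows that the limiting sign is $\eps^{i-i'}\eps^{j-i'}=\eps^{j-i}$.

Now suppose $j\leq i$, and let $j'=\min(j,n)$. Then
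$d_r\bF'_j\to\eps^{j-j'}\cdot\bF_{p+j'}$, and $p+j'-i$ lies in $[n,p]$. Condition
\eqref{eqn:Signs} for the first polygon gives the limiting sign
$\eps^{j-j'}\eps^{p+j'-i-n}=\eps^{j-i}$.

There are finitely many pairs and no limiting minor vanishes, so all signs are correct
for large $r$.
\end{proof}

Amalgamating $n$ copies of a Chebyshev polygon gives the polygon we need.

\begin{corollary}\label{cor:Square}
For every $\eps$ of the form \eqref{eqn:Epsilon} there is an $\eps$-polygon with $4n$
sides.
\end{corollary}

\subsection{The Angles of a Signed Polygon}
The minors of the variables have mixed signs. Nevertheless the additivity of angles
produces a definite angle, which will be the source of maximality.

\begin{proposition}\label{prop:Definite}
In an $\eps$-polygon with $4n$ sides the angle $T_{2n}^{0,n}$ is definite.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:HalfTurn} we can represent $\bF_i$ by $g\bE_i$ for $0\leq i\leq n$.
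These flags are transverse to $\bF_{2n}$. Use the coordinates of
Lemma~\ref{lem:Additive} with $\bF_{2n}=(0,1)$, and let $x_b\in\R^n$ be the upper half
of the vector $ge_b$.

Fix $0\leq i<n$ and put $T=T_{2n}^{i,i+1}=Z_{i+1}-Z_i$. For some $l$ the Lagrangians of
$\bF_i$ and $\bF_{i+1}$ are spanned by $ge_l,\dots,ge_{l+n-1}$ and by
$ge_{l+1},\dots,ge_{l+n}$. Therefore $T$ kills $x_{l+1},\dots,x_{l+n-1}$. The ratio
\[ w=\frac{\det(x_{l+1},\dots,x_{l+n})}{\det(x_l,\dots,x_{l+n-1})}
    =\frac{\det X_{i+1,2n}}{\det X_{i,2n}} \]
has sign $\eps_n$ by \eqref{eqn:Signs}. Cramer's rule gives
$x_{l+n}\equiv(-1)^{n-1}w\,x_l$ modulo the span of $x_{l+1},\dots,x_{l+n-1}$. Hence
\[ 1=\omega(ge_l,ge_{l+n})=x_l^{t}\,T\,x_{l+n}=(-1)^{n-1}w\;x_l^{t}\,T\,x_l. \]
So $T$ is semidefinite of sign $(-1)^{n-1}\eps_n$, which does not depend on $i$. By
additivity $T_{2n}^{0,n}$ is semidefinite. It is invertible because $X_{0,n}$ is.
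\end{proof}

\subsection{Comparison with Total Positivity}

\begin{proposition}\label{prop:NotPositive}
Let $n\geq3$, $\eps_1=1$ and $\eps_3=-1$. In an $\eps$-polygon with $4n$ sides the
triple $(\bF_n,\bF_0,\bF_{2n})$ is not positive.
\end{proposition}
\begin{proof}
We may assume $\bF_i=\bE_i$ for $0\leq i\leq n$. Up to positive factors, a basis
adapted to $(\bF_n,\bF_0)$ has the form $b_l=\pm e_{n+\kappa_l}$. The vectors
$e_n,e_{n+1},e_{n+2},e_{n+3}$ occur in it in this order. For $0\leq i\leq n$ the
coefficient of $\bE_{n+i}^{(k)}$ in $\bF_{2n}^{(k)}$ is
$\omega_k(\bE_i^{(k)},\bF_{2n}^{(k)})$, which has sign $\eps_k^{\,n-i}$.

Suppose the triple is positive. Taking $k=1$ shows that $e_n,\dots,e_{n+3}$ all receive
the same sign in the basis $(b_l)$. Now take $k=3$ and $i=1,2$. The coefficients of
\[ \bE_{n+1}^{(3)}=e_n\wedge e_{n+1}\wedge e_{n+2}\hspace{1pc}\text{and}\hspace{1pc}
   \bE_{n+2}^{(3)}=e_{n+1}\wedge e_{n+2}\wedge e_{n+3} \]
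have opposite signs, a contradiction.
\end{proof}

\begin{example}\label{ex:Choice}
For $n\geq3$ let $q$ be the largest odd number with $q\leq n$. If $q=n$ then
$\gcd(q,2n+2)=\gcd(q,2)=1$. If $q=n-1$ then $\gcd(q,2n+2)=\gcd(q,4)=1$. In both cases
$\pi/4<\theta<\pi/2$, so \eqref{eqn:Epsilon} gives $\eps_1=1$ and $\eps_3=-1$.
\end{example}

\section{The Punctured Torus}\label{sec:Torus}

Fix an $\eps$-polygon $(\bF_i)$ with $4n$ sides. We regard it as a square with vertices
$\bP_j=\bF_{jn}$, each side of which is a half-turn. In this section we attach to it a
representation of the free group of rank two. By \eqref{eqn:Signs} the vertices are
pairwise transverse, with $\sgn\omega(\bP_j,\bP_{j+1})=1$ and
$\sgn\omega(\bP_j,\bP_{j+2})=\eps^n$. Moreover $\bP_{j+4}=-\bP_j$.

\subsection{Generators and Their Commutator}
Let $h_0\in G$ be the diagonal matrix with entries $\pm1$ such that
$h_0\bE_0=\eps^n\cdot\bE_0$. Then also $h_0\bE_n=\eps^n\cdot\bE_n$. For $j=0,1$ choose
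$g_j\in G$ sending $(\bE_0,\bE_n)$ to $(\bP_j,\eps^n\cdot\bP_{j+2})$, and put
\[ M_j=g_j\,h_0d_r\,g_j^{-1}. \]
Extend this to all $j\in\Z$ by $M_{j+2}=M_j^{-1}$. For $r>0$ the attracting flag of
$M_j$ is $\bP_j$. By \eqref{eqn:RankOne} and $\bP_{j+4}=-\bP_j$, for every $j$ we have
\begin{equation}\label{eqn:Generators}
 \Lambda^kM_j\to\omega_k(\,\cdot\,,\bP_{j+2}^{(k)})\,\bP_j^{(k)}
\end{equation}
as $r\to\infty$, after division by a positive scalar.

The boundary curve is represented by the commutators $C_j=M_jM_{j+1}M_{j+2}M_{j+3}$.
They satisfy $M_jC_{j+1}M_j^{-1}=C_j$. The next lemma says that their eigenvectors
reproduce the sides of the square.

\begin{lemma}\label{lem:Commutator}
For large $r$ the eigenvalues of $C_j$ have distinct moduli, and there are half-turns
$(\bH_{j,0},\dots,\bH_{j,n})$ from the attracting to the repelling flag of $C_j$ such
that
\[ \lim_{r\to\infty}\bH_{j,i}=\bF_{jn+i},\hspace{2pc}
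   M_j\bH_{j+1,i}=\bH_{j,i},\hspace{2pc}\bH_{j+4,i}=-\bH_{j,i}. \]
\end{lemma}
\begin{proof}
By \eqref{eqn:Generators}, a multiple of $\Lambda^kC_j$ tends to
$\omega_k(\,\cdot\,,\bP_{j+1}^{(k)})\bP_j^{(k)}$. This map has rank one and a nonzero
eigenvalue. So for large $r$ we have $\lambda_k(C_j)>\lambda_{k+1}(C_j)$ for all
$k\leq n$, and the attracting and repelling flags of $C_j$ tend to $\bP_j$ and
$\bP_{j+1}$ as unoriented flags.

Let $\bH_{j,0}$ be the orientation of the attracting flag which tends to $\bP_j$.
Lemma~\ref{lem:HalfTurn} provides the half-turn and its limit, and the third identity
is clear. The flag $M_j\bH_{j+1,0}$ is an orientation of the attracting flag of $C_j$.
It tends to $\bP_j$ by \eqref{eqn:Generators}, because
$\sgn\omega(\bP_{j+1},\bP_{j+2})=1$. Hence it equals $\bH_{j,0}$ for large $r$. The
second identity now follows from the uniqueness of half-turns.
\end{proof}

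\subsection{Simplices at the Boundary}
Fix $1\leq k\leq n$ and work in $\mathbb{P}(\Lambda^k\R^{2n})$. We absorb the signs by
setting
\[ z_{j,i}=\eps_k^{\,i}\,\bH_{j,i}^{(k)},\hspace{2pc}0\leq i\leq n. \]
For fixed $j$ these vectors are linearly independent.

\begin{definition}
The \keyword{boundary simplex} $\Delta_j$ is the projectivization of the convex cone
spanned by $z_{j,0},\dots,z_{j,n}$. Its \keyword{dual} $\Delta_j^*$ is the open set of
points $[x]$ for which the numbers $\omega_k(x,z_{j,i})$ are all positive or all
negative.
\end{definition}

Both sets depend only on $j$ modulo $4$, and all congruences below are modulo $4$. By
Lemma~\ref{lem:Commutator} we have $M_j\Delta_{j+1}=\Delta_j$ and
$M_j\Delta^*_{j+1}=\Delta^*_j$.

\begin{proposition}\label{prop:PingPong}
There are open balls $B_j$ around the points $[\bP_j^{(k)}]$, $j\in\Z/4\Z$, such that
for all large $r$:
\begin{enumerate}
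\item $M_j\overline{B_l}\subset B_j$ if $l\not\equiv j+2$,
\item $M_j\Delta_l\subset B_j$ if $j\equiv l$ or $j\equiv l+1$,
\item $\overline{B_j}\subset\Delta_l^*$ if $j\equiv l+2$ or $j\equiv l+3$,
\item $\Delta_j\subset\Delta_l^*$ if $j\not\equiv l$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $j\in\{l+2,l+3\}$ and $0\leq i\leq n$ the difference $jn-(ln+i)$ lies in $[n,3n]$.
By \eqref{eqn:Signs} the numbers
\begin{equation}\label{eqn:Constant}
 \omega_k\big(\eps_k^{\,i}\bF_{ln+i}^{(k)},\,\bP_j^{(k)}\big),\hspace{2pc}0\leq i\leq n,
\end{equation}
are nonzero and have one sign. Choose the balls so small that this remains true when
$\bP_j^{(k)}$ is replaced by a point of $\overline{B_j}$. Then (3) holds for large $r$.
Shrink them further so that $\overline{B_l}$ misses the hyperplane orthogonal to
$\bP_j^{(k)}$ when $j\not\equiv l$. Then (1) follows from \eqref{eqn:Generators}. So
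does (2), since by \eqref{eqn:Constant} the limit of $\Delta_l$ misses the hyperplanes
orthogonal to $\bP_{l+2}^{(k)}$ and $\bP_{l+3}^{(k)}$.

Statement (4) says that $\omega_k(z_{l,i},z_{j,i'})$ has one sign for all $i,i'$. It is
symmetric in $j$ and $l$, so we may take $j=l+2$ or $j=l+1$. For $j=l+2$ the difference
of indices $2n+i'-i$ lies in $[n,3n]$, and \eqref{eqn:Signs} gives the sign $\eps_k^n$.
For $j=l+1$ it gives
\begin{equation}\label{eqn:Adjacent}
 \omega_k(z_{l,i},z_{l+1,i'})>0\hspace{2pc}\text{if }i\leq i'.
\end{equation}
For $i\geq i'$ we look from the opposite corner of the square. The matrix
$M_{l-1}=M_{l+1}^{-1}$ sends $z_{l,i}$ and $z_{l+1,i'}$ to positive multiples of
$z_{l-1,i}$ and $z_{l+2,i'}$. So the sign we want is that of
\[ \omega_k(z_{l-1,i},z_{l+2,i'})=(-1)^k\omega_k(z_{l+3,i},z_{l+2,i'})
   =\omega_k(z_{l+2,i'},z_{l+3,i}). \]
This is positive by \eqref{eqn:Adjacent}.
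\end{proof}

We now fix $r$ so large that Proposition~\ref{prop:PingPong} holds for every $k$.

\section{Closed Surfaces}\label{sec:Closed}

In this section we glue two copies of the punctured torus as in \eqref{eqn:GenusTwo}.
Conjugate everything so that $\bH_{0,i}=\bE_i$, and write $C=C_0=[M_0,M_1]$. By
Lemma~\ref{lem:Commutator} we have $C\bH_{4,i}=\bH_{0,i}$, so $-C$ fixes the oriented
flags $\bE_0$ and $\bE_n$. Since $\bE_0$ is attracting, $C=-d(\mu)$ with $\mu$ dominant.

\subsection{The Half Rotation}
Every matrix $d(\nu)\Omega$ has square $-\id$ and conjugates $C$ to $C^{-1}$. For $n=1$
these are the half rotations about the points of the axis of $C$, and any of them will
do. For larger $n$ we have to choose $\nu$ so that the eigenvalues are reordered
according to the standard half-turn.

Fix $\varrho>\mu(0)$. Define $\nu(i)=\sqrt{\varrho^2-\mu(i)^2}$ for $1\leq i\leq n$,
extend it by $\nu(i+n)=-\nu(i)$, and put
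\[ J=d(R\nu)\,\Omega,\hspace{2pc}R>0. \]
Again fix $k$. For a $k$-element set $I\subset\Z/2n\Z$ we write $\mu(I)$ and $\nu(I)$
for the sums over $I$. Let $I_i=i+\{\kappa_1,\dots,\kappa_k\}$ be the index set of
$\bE_i^{(k)}$.

\begin{lemma}\label{lem:Weights}
There is $\delta>0$ such that for all $R>0$, $t\in\R$ and $I\notin\{I_0,\dots,I_n\}$,
\[ R\nu(I)-t\mu(I)\leq\max_{0\leq i\leq n}\big(R\nu(I_i)-t\mu(I_i)\big)-\delta R. \]
\end{lemma}
\begin{proof}
The points $(\mu(i),\nu(i))$ lie on a circle about the origin. Since
$\mu(1)>\dots>\mu(n)$, their arguments $\phi_i$ can be chosen strictly increasing, with
$\phi_{i+n}=\phi_i+\pi$. A set $I$ maximizes $\mu(I)\cos\phi+\nu(I)\sin\phi$ if and only
if it consists of $k$ points nearest to the direction $\phi$. Such a set is a cyclic
interval. The interval $\{l,\dots,l+k-1\}$ is a maximizer exactly on the arc
\[ \tfrac12(\phi_{l-1}+\phi_{l+k-1})\leq\phi\leq\tfrac12(\phi_l+\phi_{l+k}). \]
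These arcs tile the circle in the order of $l$. As $\mu$ is dominant, $I_0$ is the only
maximizer for $\phi=0$ and $I_n$ is the only one for $\phi=\pi$. So for
$0\leq\phi\leq\pi$ every maximizer is one of $I_0,\dots,I_n$. By compactness all other
sets fall short by a uniform $\delta>0$. Multiplying by $\sqrt{R^2+t^2}\geq R$ gives
the claim.
\end{proof}

We give each properly convex open set its Hilbert metric, the logarithm of the cross
ratio.

\begin{lemma}\label{lem:Crossing}
Let $K\subset\Delta_0^*$ be compact and let $B$ be a properly convex open neighborhood
of $\Delta_0$. For every sufficiently large $R$ we have $JC^tK\subset B$ for all
$t\in\Z$. For such an $R$ the diameter of $JC^tK$ in $B$ decays exponentially with
$|t|$.
\end{lemma}
\begin{proof}
Write $\psi=R\nu-t\mu$, so that $JC^t=\pm d(\psi)\Omega$. If $e_I$ denotes a wedge of
the basis vectors indexed by $I$, then $\Omega x=\sum_I\omega_k(x,e_I)e_I$. We take
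$z_{0,i}=\pm e_{I_i}$ and obtain
\[ \pm JC^tx=\sum_{i=0}^n\exp(\psi(I_i))\,\omega_k(x,z_{0,i})\,z_{0,i}
   +\sum_{I\notin\{I_0,\dots,I_n\}}\exp(\psi(I))\,\omega_k(x,e_I)\,e_I. \]
Each point of $K$ has a unit representative $x$ for which all $\omega_k(x,z_{0,i})$
exceed a fixed positive constant. The first sum then represents a point of $\Delta_0$.
By Lemma~\ref{lem:Weights} the ratio of the norms of the second and first sums is
$O(\exp(-\delta R))$, uniformly in $x$ and $t$. This proves the first claim.

Now fix $R$. As $t\to-\infty$ the term $I_0$ dominates all others by a factor
exponential in $|t|$, and as $t\to+\infty$ the term $I_n$ does. So $JC^tK$ converges
exponentially fast to a vertex of $\Delta_0$, which is a point of $B$.
\end{proof}

\subsection{Eigenvalue Gaps}
Let $\Gamma=\langle\alpha_0,\alpha_1,\beta_0,\beta_1\mid
[\alpha_0,\alpha_1][\beta_0,\beta_1]\rangle$ be the surface group of genus two. Since
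$JCJ^{-1}=C^{-1}$, we can define $\rho\colon\Gamma\to G$ by
\[ \rho(\alpha_j)=M_j,\hspace{2pc}\rho(\beta_j)=JM_jJ^{-1}. \]

We will use Birkhoff's theorem \cite{Bir}: a projective map between properly convex
open sets whose image has diameter $L$ is $\tanh(L/4)$-Lipschitz. Suppose that
$\Lambda^kg$ maps the closure of a properly convex open set into this set and is
$\tau$-Lipschitz on it, with $\tau<1$. The eigenvalues of its derivative at the fixed
point have modulus at most $\tau$. They are the ratios of the remaining eigenvalues of
$\Lambda^kg$ to the one belonging to the fixed point. Therefore
\begin{equation}\label{eqn:Birkhoff}
 \lambda_{k+1}(g)/\lambda_k(g)\leq\tau.
\end{equation}

\begin{theorem}\label{thm:Anosov}
For large $R$ the representation $\rho$ is Borel Anosov.
\end{theorem}
\begin{proof}
We fix $k$ and verify the estimate of Theorem~\ref{thm:Known}(1) for all large $R$.

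\emph{Normal forms.}
Let $F=\langle\alpha_0,\alpha_1\rangle$, which acts through $\rho$. Put
$\alpha_{j+2}=\alpha_j^{-1}$ and $c=\alpha_0\alpha_1\alpha_2\alpha_3$. Define
$p_j\in F$ for $j\in\Z$ by $p_0=1$ and $p_{j+1}=p_j\alpha_j$. Then
\[ p_{j-1}=p_j\alpha_{j+1},\hspace{2pc}p_{j+4}=cp_j,\hspace{2pc}
   p_j\Delta_j=\Delta_0,\hspace{2pc}p_j\Delta_j^*=\Delta_0^*. \]
Given $g\in F\setminus\langle c\rangle$, choose $a,b\in\Z$ so that the reduced word
$h=p_a^{-1}gp_b$ is as short as possible. If $h=1$ then $a\not\equiv b$. If $h\neq1$,
comparing with $a\pm1$ and $b\pm1$ shows that $h$ begins with $\alpha_{a+2}$ or
$\alpha_{a+3}$, and ends with $\alpha_b$ or $\alpha_{b+1}$. We call a triple $(a,h,b)$
with these properties reduced. Thus every $g\in F\setminus\langle c\rangle$ lies in
$\langle c\rangle\, p_ahp_b^{-1}\langle c\rangle$ for a reduced triple with
$0\leq a,b\leq3$.

The group $\Gamma$ is the amalgam of $F$ and $\langle\beta_0,\beta_1\rangle$ along
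$\langle c\rangle$. Suppose $\gamma$ is not conjugate into either factor. Then it is
conjugate to a product of syllables outside $\langle c\rangle$, taken alternately from
the second and first factors, with the same number from each. Put each syllable in the
form above, and move the power of $c$ on its right cyclically into the next syllable.
Since $J^{-1}=-J$, we find that $\rho(\gamma)$ is conjugate to $\pm Q_1\cdots Q_N$,
where
\begin{equation}\label{eqn:NormalForm}
 Q_i=JC^{t_i}\rho(p_{a_i}h_ip_{b_i}^{-1}),\hspace{2pc}
 |\gamma|_\infty\leq 6\sum_{i=1}^N(1+|t_i|+|h_i|),
\end{equation}
and the triples $(a_i,h_i,b_i)$ are reduced with $0\leq a_i,b_i\leq3$.

\emph{The choice of $R$.}
Let $0\leq a,b\leq3$. By parts (2) and (4) of Proposition~\ref{prop:PingPong}, the
simplex $\Delta_0$ has a properly convex open neighborhood $B$ such that
\[ \alpha_jp_b^{-1}\overline B\subset B_j\quad(j\equiv b,b+1),\hspace{3pc}
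   p_ap_b^{-1}\overline B\subset\Delta_0^*\quad(a\neq b). \]
Let $K$ be the union of the sets $p_ap_b^{-1}\overline B$ with $a\neq b$ and the sets
$p_a\overline{B_j}$ with $j\equiv a+2,a+3$. By part (3) it is a compact subset of
$\Delta_0^*$. Neither $B$ nor $K$ depends on $R$. Take any $R$ for which
Lemma~\ref{lem:Crossing} holds.

\emph{Contraction.}
Consider a factor $Q=JC^t\rho(p_ahp_b^{-1})$ with
$h=\alpha_{j_1}\cdots\alpha_{j_l}$ and $l\geq1$. It is the composition
\[ B\xrightarrow{\ \alpha_{j_l}p_b^{-1}\ }B_{j_l}\xrightarrow{\ \alpha_{j_{l-1}}\ }
   \cdots\xrightarrow{\ \alpha_{j_1}\ }B_{j_1}\xrightarrow{\ JC^tp_a\ }B. \]
The first $l$ arrows belong to a finite list of maps, each of which sends the closure
of its source into its target. The last arrow sends the closure of its source into
$JC^tK$. If $h=1$ then $Q$ itself sends $\overline B$ into $JC^tK$. By Birkhoff's
theorem and Lemma~\ref{lem:Crossing} there is $\tau<1$, independent of $Q$, such that
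$Q$ is $\tau^{1+|t|+|h|}$-Lipschitz on $B$. Now \eqref{eqn:Birkhoff} and
\eqref{eqn:NormalForm} give
\[ \log(\lambda_k/\lambda_{k+1})(\rho(\gamma))\geq
   \tfrac16\log(1/\tau)\,|\gamma|_\infty. \]

Finally suppose $\gamma\neq1$ is conjugate into a factor. Then $\rho(\gamma)$ is
conjugate to a cyclically reduced word $M_{j_1}\cdots M_{j_l}$ with
$l\geq|\gamma|_\infty$. By part (1) of Proposition~\ref{prop:PingPong} this word maps
$\overline{B_{j_1}}$ into $B_{j_1}$ and is a composition of $l$ uniform contractions.
Another application of \eqref{eqn:Birkhoff} finishes the proof.
\end{proof}

\subsection{Maximal Representations Which Are Not Hitchin}

\begin{proposition}\label{prop:Maximal}
The representation $\rho$ of Theorem~\ref{thm:Anosov} is maximal for one of the two
orientations of the surface.
\end{proposition}
\begin{proof}
The Lagrangian part of the limit map is continuous and transverse. So the Maslov index
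is constant on positively oriented triples of $\partial\Gamma$, and it takes the
opposite value on negatively oriented ones. The attracting points of $\alpha_0$,
$\alpha_1$ and $\alpha_0^{-1}$ are sent to $\bF_0$, $\bF_n$ and $\bF_{2n}$. By
Proposition~\ref{prop:Definite} this triple has index $\pm n$. The claim follows from
Theorem~\ref{thm:Known}(3).
\end{proof}

\begin{theorem}\label{thm:Main}
Let $n\geq3$ and let $S$ be a closed oriented surface of genus at least two. There is a
Zariski dense representation $\pi_1(S)\to\SP(2n,\R)$ which is maximal and Borel Anosov
but not Hitchin.
\end{theorem}
\begin{proof}
Take $\eps$ as in Example~\ref{ex:Choice} and an $\eps$-polygon with $4n$ sides as in
Corollary~\ref{cor:Square}. Theorem~\ref{thm:Anosov} and
Proposition~\ref{prop:Maximal} give a maximal Borel Anosov representation $\rho$ for a
suitably oriented surface of genus two. The surface $S$ is an orientation preserving
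finite cover of this one. The restriction of $\rho$ to $\pi_1(S)$ is Borel Anosov with
the same limit map, so it is maximal. Its limit curve contains $\bF_0$, $\bF_n$ and
$\bF_{2n}$. By Proposition~\ref{prop:NotPositive} and Theorem~\ref{thm:Known}(4) it is
not Hitchin.

These three properties survive small deformations, because the maximal and the Hitchin
representations each form a union of connected components. The pairs which generate a
Zariski dense subgroup form a nonempty Zariski open subset of $G\times G$ \cite{AB}.
Choose such a pair $(M_0',M_1')$ close to $(M_0,M_1)$. As $C$ has distinct real
eigenvalues, the new commutator equals $-g\,d(\mu')\,g^{-1}$ for some $g\in G$ close to
$\id$. It is inverted by $J'=gJg^{-1}$. So $M_0'$, $M_1'$ and $J'$ define a Zariski
dense representation of $\Gamma$ close to $\rho$. Its restriction to $\pi_1(S)$ is
still Zariski dense, since $G$ is connected.
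\end{proof}

For $n=1$ every maximal representation is Fuchsian \cite{Gol}, and for $n=2$ every
maximal Borel Anosov representation is Hitchin \cite{Dav}. So we have a complete answer
to the question of the introduction.

\begin{corollary}
For a closed oriented surface of genus at least two, all maximal Borel Anosov
representations into $\SP(2n,\R)$ are Hitchin if and only if $n\leq2$.
\end{corollary}

\subsection{Comparing Different Signs}
When $n$ is odd, the vector $\eps$ can be read off from the representation.

\begin{proposition}
Let $n$ be odd and let $S$ be a closed oriented surface of genus at least two. The
space of maximal Borel Anosov representations $\pi_1(S)\to\SP(2n,\R)$ has at least
$\varphi(2n+2)/2$ connected components.
\end{proposition}
\begin{proof}
For three pairwise transverse flags choose orientations and put
$\eta=\sgn X_{12}\cdot\sgn X_{23}\cdot\sgn X_{13}$. Each flag occurs twice, so $\eta$
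does not depend on the orientations. Exchanging two flags multiplies $\eta_k$ by
$(-1)^k$. Hence $(\eta_k\eta_1^k)_{k\leq n}$ is a locally constant function of the
unordered triple. It takes a single value on the limit curve of a Borel Anosov
representation. Attracting flags vary continuously, so this value does not change under
deformation through Borel Anosov representations.

Each $q\leq n$ prime to $2n+2$ gives a maximal Borel Anosov representation of
$\pi_1(S)$, as in the proof of Theorem~\ref{thm:Main}. For the triple
$(\bF_0,\bF_n,\bF_{2n})$ we have $\eta=\eps^n=\eps$, and $\eps_1=1$ because
$\theta<\pi/2$. The invariant is therefore $\eps$. Since $(n+1)\theta=q\pi/2$, the
sequence $\eps_1,\dots,\eps_n$ changes sign exactly $(q-1)/2$ times. So the
$\varphi(2n+2)/2$ possible values of $q$ give different invariants.
\end{proof}

\begin{remark}
For $n\leq2$ the only units modulo $2n+2$ are $\pm1$. The construction then produces
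only $\eps=(1,\dots,1)$, in agreement with Davalo's theorem. For $n\geq3$ we have not
determined which components of the space of maximal representations contain a Borel
Anosov representation.
\end{remark}

\end{document}
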